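\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GT}{\mathrm{G/TOP}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{Uniform lattices act freely on $S^n\times \R^k$ when their finite subgroups act freely on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a uniform lattice in a connected linear Lie group, and suppose that each finite subgroup of $\Gamma$ acts freely on a sphere. A free, proper, cocompact topological action of $\Gamma$ on some $S^n\times\R^k$ is obtained by surgery on a family of Swan complexes. This settles the cocompact space form problem for lattices without dihedral subgroups. Dihedral subgroups can be allowed after multiplying by any sphere of dimension at least two. One step of the proof also gives free smooth actions of rank three $p$-groups, $p$ odd, on products of three spheres.
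\end{abstract}

I. Madsen, C. B. Thomas and C. T. C. Wall \cite{MTW} proved that a finite group acts freely on a sphere exactly when its subgroups of order $p^2$ and $2p$ are cyclic, for all primes $p$. The first condition says that the cohomology is periodic; the second is Milnor's \cite{Milnor}. For infinite groups the \emph{space form problem} asks which groups act freely and properly discontinuously on some $S^n\times\R^k$, and when the quotient can be compact (see \cite{WallProblems} and the survey \cite{HP2}). The finite subgroups must have periodic cohomology. The noncompact problem was solved by F. Connolly and S. Prassidis \cite{CP} for groups of finite virtual cohomological dimension, and by A. Adem and J. H. Smith \cite{AS} for countable groups with periodic cohomology. Compact quotients have been constructed for particular families. Notably, I. Hambleton and E. K. Pedersen \cite{HP1,HP2} found crystallographic examples which contain dihedral groups.

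Throughout, $\Gamma$ is a virtually torsion-free discrete group with a smooth, proper, cocompact action on $\R^k$. Crystallographic groups and uniform lattices in connected linear Lie groups are examples. We will show that the conditions of Madsen, Thomas and Wall on the finite subgroups suffice for a free cocompact action of $\Gamma$ on $S^n\times\R^k$, and that periodicity alone suffices on $S^n\times S^m\times\R^k$ for every $m\ge2$. Thus, when $\Gamma$ has no dihedral subgroup of order $2p$ with $p$ odd, it is a cocompact space form group if and only if its finite subgroups have periodic cohomology. We do not decide which groups with such dihedral subgroups act on $S^n\times\R^k$ itself, and our actions of $\Gamma$ are topological rather than smooth.

The construction resembles that of J. F. Davis's action of $S_3\times S_3$ on $S^3\times S^3$ \cite{Davis98}. There one builds a Poincar\'e complex from Swan complexes, reduces its Spivak bundle by a transfer, disposes of the surgery obstruction by a product formula, and recognizes the universal cover. Davis computes the relevant $L$-group. That is not practical for $\Gamma$. For $S^n\times S^m\times\R^k$ we follow Davis in using the product formula, here with a sphere; for $S^n\times\R^k$ we use Dress's induction theorem. Induction is used in the same spirit in \cite{MTW} and \cite{FH}.

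We begin with the Swan complexes. Let a finite group $Q$ act on a complex $N$, and write $N_{hQ}=EQ\times_QN$. Call an oriented fibration over $N_{hQ}$ with fiber $S^{d-1}$, $d\ge4$ even, \emph{free} if for each $x\in N$ its Euler class restricts to an element of order $|Q_x|$ in $H^d(Q_x;\Z)$. Write $\xi^{*l}$ for the $l$-fold fiberwise join of $\xi$. The Euler class of $\xi^{*l}$ is the $l$-th power of that of $\xi$, so $\xi^{*l}$ is free if $\xi$ is.

We use the following results of R. G. Swan \cite{Swan} (see also \cite{WallPeriodic}). Suppose that $K$ is a finite group whose period divides $d$, so that $H^d(K;\Z)\cong\Z/|K|$. Each generator is the Euler class of a fibration over $BK$, unique up to oriented equivalence. Its total space is homotopy equivalent to $\Sigma/K$, where $\Sigma\simeq S^{d-1}$ is a free $K$-complex of dimension $d-1$. All sufficiently divisible join powers have total space of finite homotopy type.

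The first lemma is a relative form of the construction in \cite{CP}.

\begin{lemma}\label{fib}
Let $(N,L)$ be a finite $Q$-CW pair whose isotropy groups have periodic cohomology. If $\xi$ is a free fibration over $L_{hQ}$, then some $\xi^{*l}$ extends to a free fibration over $N_{hQ}$.
\end{lemma}

\begin{proof}
After taking joins, we may assume that $d>\dim N+1$ and that $d$ is divisible by the periods of all isotropy groups. It is enough to treat a single cell $Q/K\times D^j$. We then have a fibration over $BK\times S^{j-1}$, to be extended over $BK\times D^j$.

For $j=0$ use Swan's existence theorem. For $j=1$ the Euler classes at the two ends generate $H^d(K;\Z)$. Their $\varphi(|K|)$-th powers are equal, where $\varphi$ is Euler's function, so the corresponding join powers are equivalent.

For $j\ge2$, let $\mathcal A(\Sigma)$ be the space of equivariant self-maps of degree one of the Swan complex $\Sigma$ which occurs over $BK$. Obstruction theory computes $\pi_i\mathcal A(\Sigma)$ from the finitely generated groups $H^s(\Sigma/K;\pi_{s+i}\Sigma)$. For $i=0$ it shows that $\mathcal A(\Sigma)$ is connected. For $0<i<d-1$ these groups are finite, since $\Sigma$ and $\Sigma/K$ are rationally odd-dimensional spheres. So the obstruction to extension is an element $\theta$ of the finite group $\pi_{j-2}\mathcal A(\Sigma)$, and it is zero if $j=2$.

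The obstruction for $\xi^{*l}$ is $\theta*\dots*\theta$. This is the sum of the $l$ classes $1*\dots*\theta*\dots*1$. They are conjugate under permutations of the join factors. These permutations have degree one, so they are equivariantly homotopic to the identity, and the $l$ classes are equal. The obstruction is therefore the image of $l\theta$, and vanishes for suitable $l$.
\end{proof}

Next we need linear models. The following lemma is close to results of W. L\"uck and R. Oliver \cite{LO}, which \"O. \"Unl\"u and E. Yal\c{c}\i n \cite{UY1} applied to families of representations that factor through one finite group. The use of the Chern character to show that an obstruction has finite order is modelled on J. Pardon \cite{Pardon}.

\begin{lemma}\label{bundle}
Let a finite group $H$ act smoothly on a closed manifold $N$. Let $\chi$ be a class function on $H$ whose restriction to each isotropy group is a character. Then for some $l\ge1$ there is a complex $H$-vector bundle $V$ over $N$ whose fiber at each $x$ has character $l\chi|_{H_x}$. It can be chosen so that the rational Chern classes of the underlying bundle vanish.
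\end{lemma}

\begin{proof}
Choose a smooth equivariant triangulation in which the stabilizer $H_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise. Let $R_\sigma$ be the subgroup of the representation ring of $H_\sigma$ spanned by the irreducible constituents of $\chi|_{H_\sigma}$. If $\sigma$ is a face of $\tau$, restriction carries $R_\sigma$ into $R_\tau$. So the equivariant cochains $b$ with $b(\sigma)\in R_\sigma$ form a complex $C^*$ of finitely generated free abelian groups. Replace $\chi$ by a multiple, so that each constituent has multiplicity greater than $\dim N$.

The bundle exists over the $1$-skeleton, because representations with equal characters are isomorphic. Suppose that it has been built over the $j$-skeleton, $j\geq 1$. Over the boundary of a $(j+1)$-simplex $\tau$ it splits as $\bigoplus_\rho\rho\otimes V_\rho$, where $\rho$ runs through the basis of $R_\tau$. It extends over the orbit of $\tau$ exactly when all the $V_\rho$ are trivial. These bundles are in the stable range, so there is no obstruction when $j$ is odd. When $j$ is even, Bott's theorem identifies the obstruction with the cochain $o\in C^{j+1}$ given by
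$$o(\tau)=\sum_\rho\langle\ch V_\rho,[\partial\tau]\rangle\,\rho .$$

Extend $V$ over an invariant neighborhood of the $j$-skeleton, make it smooth, and choose an invariant connection. Over each $j$-simplex $\sigma$ this gives connections on the multiplicity bundles $V_\rho$ for $H_\sigma$. Using their Chern character forms, put
$$c(\sigma)=\sum_\rho\Bigl(\int_\sigma\ch V_\rho\Bigr)\rho,\qquad c\in C^j\otimes\R .$$
The forms are additive under direct sums, so this definition is compatible with restriction to subgroups. Hence $\delta c=o$. This is a system of linear equations with integer coefficients, so there is also a $b\in C^j\otimes\Q$ with $\delta b=o$.

Replace $V$ by a multiple, and scale $o$, $c$ and $b$ accordingly, so that $b$ is integral. Alter each $V_\rho$ in the interior of each $j$-simplex, equivariantly, by the element of $\pi_j(BU)=\Z$ prescribed by $-b$. The new obstruction is $o-\delta b=0$, so the new bundle extends over the $(j+1)$-skeleton.

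Finally, taking dimensions of representations defines a map $H^j(C^*\otimes\R)\to H^j(N;\R)$ which is defined over $\Q$. The degree $j$ part of the Chern character of the new underlying bundle is the image of $[c-b]$. It is a rational class, so it is also the image of a class in $H^j(C^*\otimes\Q)$. Add a cocycle representing that class to $b$, before clearing denominators. Then this part of the Chern character vanishes. The later steps only take multiples and alter higher simplices, so it remains zero.
\end{proof}

Now fix a torsion-free normal subgroup $\Gamma_0$ of finite index in $\Gamma$. Put $Q=\Gamma/\Gamma_0$ and $N=\R^k/\Gamma_0$. Then $N$ is a closed smooth $Q$-manifold, its isotropy groups are isomorphic to finite subgroups of $\Gamma$, and $N_{hQ}=B\Gamma$. If $X$ is a space with fundamental group $\Gamma$ and $H\le Q$, let $X_H$ be the cover corresponding to the preimage of $H$. Call $H$ \emph{linear} if each isotropy group $H_x$ acts freely on the unit sphere of some nonzero unitary representation.

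\begin{proposition}
Suppose that the finite subgroups of $\Gamma$ have periodic cohomology. Then there are an odd integer $n\ge7$ and a finite Poincar\'e complex $X$ of dimension $n+k$, with fundamental group $\Gamma$, such that:
\begin{enumerate}
\item For every linear subgroup $H$, the cover $X_H$ is homotopy equivalent to a closed manifold $S(V_H)/H$. Here $V_H$ is a complex $H$-vector bundle over $N$, and $H$ acts freely on its $S^n$-bundle $S(V_H)$.
\item The Spivak bundle of $X$ has a topological reduction.
\end{enumerate}
\end{proposition}

\begin{proof}
For $g$ of order $r$ put $\psi(g)=\mu(r)/\varphi(r)$, where $\mu$ is the M\"obius function. Suppose that $K$ acts freely on the sphere of a representation, and let $U$ be the sum of the Galois conjugates of that representation. The eigenvalues on $U$ of an element of order $r$ are the primitive $r$-th roots of unity, all with the same multiplicity. So $U$ has character $(\dim U)\psi$.

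It follows that, for a linear subgroup $H$, some positive multiple of $\psi$ restricts on each $H_x$ to the character of a representation which is free away from the origin. Lemma \ref{bundle} gives a bundle $V_H$ such that $H$ acts freely on $S(V_H)$. The fibration $S(V_H)_{hH}\to N_{hH}$ is then free, and its join powers come from the multiples of $V_H$.

Lemma \ref{fib}, with $L$ empty, gives a free fibration $\xi$ over $N_{hQ}$. Pass to join powers and multiples so that $\xi$ and all the $S(V_H)$ have the same fiber dimension. Now apply Lemma \ref{fib} to the $H$-pair $(N\times I,N\times\partial I)$, with $\xi$ at one end and $S(V_H)_{hH}$ at the other. It shows that the two fibrations have equivalent join powers. There are only finitely many $H$. So after one more join we may assume that $\xi$ restricts to $S(V_H)_{hH}$ over $N_{hH}$ for every linear $H$. We may also assume that its fiber is $S^n$ with $n\ge7$, and that its total space over each $BQ_x$ has finite homotopy type.

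Let $X$ be the total space of $\xi$. It is obtained by attaching one piece $\Sigma/K\times D^j$ for each cell $Q/K\times D^j$ of $N$, so it has the homotopy type of a finite complex. It has fundamental group $\Gamma$ and satisfies (1). The trivial subgroup is linear, so a finite cover of $X$ is homotopy equivalent to a closed manifold. Hence $X$ is a Poincar\'e complex.

The obstruction to a topological reduction lies in $[X,B(\GT)]$, the value on $X$ of a generalized cohomology theory. By the transfer, its localization at a prime $p$ injects into the corresponding group for $X_P$, where $P$ is a Sylow $p$-subgroup of $Q$. A $p$-group with periodic cohomology is cyclic or generalized quaternion, so $P$ is linear. By (1) the obstruction vanishes on $X_P$. This holds for every $p$, which proves (2).
\end{proof}

The universal covers will be recognized with a standard fact.

\begin{lemma}\label{cover}
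Let $F$ be a closed simply connected manifold of dimension $f\ge7$. Suppose that a topological manifold $W$ has a proper homotopy equivalence to $F\times\R^k$ whose normal invariant in $[F,\GT]$ is trivial. Then $W$ is homeomorphic to $F\times\R^k$.
\end{lemma}

\begin{proof}
The ends of $W$ are tame, with fundamental group $1$ or $\Z$. By Siebenmann's theorem \cite{Siebenmann,KS}, $W$ is the interior of a compact manifold $\overline W$. We get a homotopy equivalence of pairs $(\overline W,\partial\overline W)\to(F\times D^k,F\times S^{k-1})$ with trivial normal invariant.

In the surgery exact sequence of this pair \cite{WallBook,KS}, the relative $L$-group which acts on the structure set is zero for $k\ge3$. For $k\le2$ it is $L_{f+1}(\Z)$, the $L$-group of the trivial group. Each of its elements is then the obstruction of the product with $D^k$ of a normal map to $F\times I$ rel boundary, namely a connected sum with Milnor or Kervaire problems. So the action is trivial in every case, and $\overline W\cong F\times D^k$.
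\end{proof}

\begin{theorem}
Let $\Gamma$ be virtually torsion-free and act smoothly, properly and cocompactly on $\R^k$. Suppose that its finite subgroups have periodic cohomology. Then there is an odd $n$ with the following properties.
\begin{enumerate}
\item For every $m\ge2$, the group $\Gamma$ acts freely, properly discontinuously and cocompactly on $S^n\times S^m\times\R^k$.
\item If all subgroups of $\Gamma$ of order $2p$, $p$ prime, are cyclic, then $\Gamma$ acts freely, properly discontinuously and cocompactly on $S^n\times\R^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $X$ and $n$ from the proposition. The reduction of the Spivak bundle gives a degree one normal map $g:M_0\to X$, with surgery obstruction
$$\sigma\in L^h_{n+k}(\Z\Gamma).$$
All $L$-groups and homology groups are twisted by the orientation character of $X$.

(1) The product formula \cite{Ranicki80} says that $g\times\mathrm{Id}_{S^m}$ has obstruction $\sigma\otimes\sigma^*(S^m)$. The symmetric signature $\sigma^*(S^m)$ is zero, since $S^m$ bounds a disk. So $g\times\mathrm{Id}$ is normally bordant to a homotopy equivalence $M\to X\times S^m$.

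The $\Gamma_0$-cover of $M$ is homotopy equivalent to the closed manifold $S(V_1)\times S^m$. Hence $\widetilde M$ is properly homotopy equivalent to $S^n\times S^m\times\R^k$. The normal invariant is pulled back from the factor $S^n\times\R^k$, and $\pi_n(\GT)=0$ because $n$ is odd. Lemma \ref{cover} identifies $\widetilde M$ with $S^n\times S^m\times\R^k$, and $\Gamma$ acts as the group of the covering.

(2) Let $\mathcal H$ consist of the $2$-hyperelementary subgroups of $Q$ and the $p$-elementary subgroups for odd $p$. Every $H\in\mathcal H$ is linear. Indeed, an isotropy group $H_x$ is solvable, and its subgroups of order $p^2$ and $2p$ are cyclic by hypothesis. Its subgroups of odd order are nilpotent, so those of order $pq$ are cyclic too. By Zassenhaus's theorem, a solvable group in which all subgroups of order $pq$ are cyclic, for all primes $p$ and $q$, acts freely on a representation sphere \cite[Theorem 6.1.11]{Wolf}.

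We use two general theorems. The first is due to A. Ranicki \cite[\S17, \S18 and Appendix A]{Ranicki92}. For a finite Poincar\'e complex $Y$ of dimension $j\ge5$ with topologically reducible Spivak bundle, the obstructions of all degree one normal maps to $Y$ form one coset of the image of the assembly map
$$A:H_j(Y;\mathbb L\langle1\rangle)\to L^h_j(\Z[\pi_1Y]).$$
For $H\in\mathcal H$, the restriction $\Res_H\sigma$ is the obstruction of a normal map to $X_H$. Since $X_H$ is homotopy equivalent to a closed manifold, its coset contains zero. Thus
$$\Res_H\sigma=A(\delta_H)\qquad\text{for some }\delta_H\in H_{n+k}(X_H;\mathbb L\langle1\rangle).$$

The second is due to A. Dress \cite{Dress}. Let $GW(H)$ be the Grothendieck--Witt ring of $\Z H$-lattices with an invariant nonsingular symmetric form. There are elements $x_H\in GW(H)$ with
$$1=\sum_{H\in\mathcal H}\Ind_H^Qx_H\in GW(Q).$$
Tensor product makes the $L$-groups of the covers $X_H$ into modules over these rings, satisfying Frobenius reciprocity (see \cite{FH} for infinite groups).

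A lattice with a form is a local system on $X_H$. A class in $H_{n+k}(X_H;\mathbb L\langle1\rangle)$ is represented by a cycle of quadratic complexes which is locally Poincar\'e \cite{Ranicki92}. Tensoring with the local system gives another such cycle, with the same connectivity, and this operation commutes with assembly. Hence $x_H\cdot A(\delta_H)=A(\delta'_H)$ for some $\delta'_H$. If $p_H:X_H\to X$ is the projection, we obtain
$$\sigma=\sum_H\Ind_H^Q\bigl(x_H\cdot\Res_H\sigma\bigr)
=\sum_H\Ind_H^QA(\delta'_H)=A\Bigl(\sum_Hp_{H*}\delta'_H\Bigr).$$

So the coset of obstructions for $X$ contains zero, and $X$ is homotopy equivalent to a closed topological manifold $M$. The $\Gamma_0$-cover of $M$ is homotopy equivalent to $S(V_1)$, so $\widetilde M$ is properly homotopy equivalent to $S^n\times\R^k$. Since $\pi_n(\GT)=0$, Lemma \ref{cover} shows that $\widetilde M\cong S^n\times\R^k$.
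\end{proof}

Lemma \ref{bundle} also has two consequences for finite groups, for which no surgery is needed. A complex representation has \emph{fixity at most $f$} if no element other than the identity fixes a subspace of dimension greater than $f$. Adem, Davis and \"Unl\"u \cite{ADU} obtained from such a representation a free action on a product of $f+1$ spheres, under a restriction on the order of the group. Without that restriction, \"Unl\"u and Yal\c{c}\i n \cite{UY2} obtained a free action on a finite complex of this homotopy type. M. Klaus \cite{Klaus} did the same for $p$-groups of rank three, $p$ odd, with three spheres. Davis \cite{Davis16} turns such complexes into smooth actions at the cost of one more sphere. That sphere is not needed in either case.

\begin{theorem}
\begin{enumerate}
\item A finite group with a representation of fixity at most $f$ acts freely and smoothly on a product of $f+1$ spheres.
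\item For $p$ odd, every $p$-group of rank three acts freely and smoothly on a product of three spheres.
\end{enumerate}
\end{theorem}

\begin{proof}
The $K$-theory of a product of spheres is torsion-free. So if $N$ in Lemma \ref{bundle} is such a product and $V$ has large rank, the underlying bundle is trivial, and $S(V)$ is diffeomorphic to the product of $N$ and a sphere.

(1) Let $U$ be the representation. Adding no loss of generality, assume $\dim U>f$; this is automatic when the group is nontrivial and $U$ is not fixed pointwise by a nontrivial element, and is what is meant by fixity in \cite{ADU}. We construct actions on products $N_i$ of $i$ spheres, for $0\le i\le f+1$, such that $\dim U^K\ge i$ for every isotropy group $K$. Let $N_0$ be a point. Given $N_i$, the class function $\chi_U-i$ is a character on each isotropy group. Let $N_{i+1}$ be the sphere bundle supplied by Lemma \ref{bundle}. An isotropy group of $N_{i+1}$ fixes a nonzero vector in a representation whose character is a multiple of $\chi_U-i$, so $\dim U^K\ge i+1$. The action on $N_{f+1}$ is therefore free.

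(2) We use a class function of M. Jackson which also appears in \cite{Klaus}. The group $P$ has a normal subgroup $A\cong(\Z/p)^2$. Let $Z\le A$ be central in $P$ of order $p$, and let $C$ be the centralizer of $A$, which has index at most $p$. Let $N_1$ be the sphere of the representation induced from a nontrivial character of $Z$. Its isotropy groups $K$ satisfy $K\cap Z=1$.

Define $\chi$ to be $p(p-1)$ at the identity, $-p$ on $A-\{1\}$, $-1$ on the elements of order $p$ outside $C$, and $0$ elsewhere. We claim that a positive multiple of $\chi$ is a character on each such $K$, and that $K$ has no nonzero fixed vector in this representation if it has rank two or more.

Suppose first that $L=K\cap A$ is nontrivial. It has order $p$ and is normal in $K$, so it is central in $K$, and $K\le C$. Then $\chi|_K$ is a positive multiple of the character induced from the reduced regular representation of $L$, on which $L$ has no fixed vectors.

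Suppose next that $K\cap A=1$. Then $(K\cap C)\times A$ has rank at most three, so $K\cap C$ is cyclic. Thus $K$ has a cyclic subgroup of index at most $p$. Since $p$ is odd, the solutions of $g^p=1$ in $K$ form a normal elementary abelian subgroup $E$ of rank at most two, and $\chi|_K$ is supported on $E$. At most $p(p-1)$ elements of $E$ lie outside $C$, so the inner product of $\chi|_E$ with each character of $E$ is a nonnegative rational number. If $E$ has rank two, exactly $p(p-1)$ elements lie outside $C$, and the inner product with the trivial character is zero. Inducing from $E$ to $K$ proves the claim.

Lemma \ref{bundle} now gives an action on a product of two spheres whose isotropy groups have rank at most one, and so are cyclic. A second application, with a multiple of the function $\psi$ from the proposition, gives a free action on a product of three spheres.
\end{proof}

\end{document}
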